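\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\by}{\mathbf y}
\newcommand{\sg}{\varsigma}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\title{Local Spectral Expanders on Cyclic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

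\begin{document}
\maketitle

\begin{abstract}
A Cayley complex on a finite abelian group $G$ is a weighted simplicial complex on the vertex set $G$ that is invariant under translations. It is a $\lambda$-local spectral expander if it is connected and the nontrivial eigenvalues of its links lie in $[-\lambda,\lambda]$. The range of interest is $\lambda<1/2$, where local expansion forces global expansion. Earlier examples of subpolynomial degree live on vector spaces over small fields.

We prove that there is an absolute constant $\lambda_0<1/2$ with the following property. For every fixed $d\ge 2$ and every sufficiently large $n$, the group $\Z/n$ carries a $d$-dimensional Cayley $\lambda_0$-local spectral expander of degree $(\log n)^{O(1)}$. Polylogarithmic degree is also attained for all abelian groups of bounded rank or bounded exponent, and degree $|G|^{o(1)}$ is attained for all finite abelian groups.
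\end{abstract}

\section{Introduction}\label{s:intro}

For a finite graph $Y$ with positive edge weights, let $\lambda(Y)$ be the norm of its random walk operator on the functions that have mean zero under the stationary measure. Throughout, $G$ is a finite abelian group and logarithms are to base $2$. The following is the abelian case of a theorem of Alon and Roichman \cite{AR}.

\begin{theorem}[Alon--Roichman]\label{t:AR}
For each $\lambda>0$, every sufficiently large $G$ has a Cayley graph $Y$ of degree $O_\lambda(\log|G|)$ with $\lambda(Y)\le\lambda$.
\end{theorem}

We study the corresponding problem for simplicial complexes. A \emph{$d$-dimensional Cayley complex} on $G$ is a pure $d$-dimensional complex $X$ on the vertex set $G$, with positive weights on its $d$-faces, such that faces and weights are invariant under translations. Its \emph{degree} is the number of neighbours of a vertex. For a face $\sigma$ with $|\sigma|\le d-1$, the \emph{link graph} $X_\sigma$ has an edge $\{a,b\}$ whenever $a,b\notin\sigma$ and $\sigma\cup\{a,b\}\in X$. The weight of this edge is the total weight of the $d$-faces that contain $\sigma\cup\{a,b\}$. We call $X$ a \emph{$\lambda$-local spectral expander} if it is connected and $\lambda(X_\sigma)\le\lambda$ whenever $1\le|\sigma|\le d-1$.

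The value $\lambda=1/2$ is a threshold. Below it, Garland's method \cite{Gar} gives $H^1(X;\R)=0$, \.Zuk's criterion \cite{Zuk} gives property (T) for $\pi_1(X)$, and Oppenheim's theorem \cite{Opp} gives $\lambda(X_\emptyset)\le\lambda/(1-\lambda)<1$. Crossing this threshold with a sparse complex is already difficult when no symmetry is required (see e.g.\ \cite{LMSY}). Random generators do not help, since a random Cayley graph of subpolynomial degree on $\Z/p$ typically has no triangles.

Conlon \cite{Con} and Conlon, Tidor and Zhao \cite{CTZ} constructed abelian Cayley complexes of polylogarithmic degree on which the walks on faces mix rapidly. Conlon's construction applies to any abelian group, but these results give no link bound below $1/2$. Over $\F_2^r$ much more is known. Golowich \cite{Gol23} obtained arbitrarily small $\lambda$ with degree $2^{O(\sqrt r)}$. Dikstein, Liu and Wigderson \cite{DLW} reduced the degree to $2^{r^\epsilon}$ and asked for degree polylogarithmic in the order of the group. In dimension two this was achieved by Mao.

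\begin{theorem}[\cite{Mao}]\label{t:mao}
For each $\lambda>0$ and infinitely many $r$, the group $\F_2^r$ carries an unweighted $2$-dimensional Cayley $\lambda$-local spectral expander of degree $r^{O_\lambda(1)}$.
\end{theorem}

These constructions are assembled from small subgroups, and a group of prime order has none. There is also an obstruction: a complex on $\Z/n$ whose generators and triangles lift to $\Z$ has $1/2$ as an eigenvalue of its vertex link (Remark \ref{r:barrier}). It is thus natural to ask whether cyclic groups carry sparse local spectral expanders at all. As far as we know, even degree $n^{o(1)}$ was not available for any fixed $\lambda<1/2$. Our main result answers this question in every dimension.

\begin{theorem}\label{t:cyclic}
There are absolute constants $\lambda_0<1/2$ and $C$ such that for all $d\ge2$ and $n\ge Cd^2$, the group $\Z/n$ carries a $d$-dimensional Cayley $\lambda_0$-local spectral expander of degree at most $(\log n)^{C\log d}$.
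\end{theorem}

For fixed $d$ this is optimal up to the value of the exponent, because the $1$-skeleton is an expanding abelian Cayley graph and therefore has degree $\Omega(\log n)$.

For a general $G$ write $G\cong\bigoplus_{j\ge1}\Z/n_j$, where $n_{j+1}\mid n_j$ and $n_j=1$ for large $j$, and let
\[
\kappa(G)=\min_{r\ge0}\,(r+\log n_{r+1}).
\]
Then $\kappa(G)=1$ for nontrivial cyclic groups, and $\kappa$ is bounded on groups of bounded rank or of bounded exponent. The choice $r=\lfloor\sqrt{\log|G|}\rfloor$ shows that always $\kappa(G)\le2\sqrt{\log|G|}$. Theorem \ref{t:cyclic} is a special case of the following.

\begin{theorem}\label{t:main}
There are absolute constants $\lambda_0<1/2$ and $C$ such that for all $d\ge2$, every finite abelian group $G$ of order at least $Cd^2$ carries a $d$-dimensional Cayley $\lambda_0$-local spectral expander of degree at most
\[
(\log|G|)^{C\kappa(G)\log d}.
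\]
For fixed $d$ this is $|G|^{o(1)}$, uniformly in $G$.
\end{theorem}

\begin{remark}
Our complexes are weighted, and the constant $\lambda_0$ is very close to $1/2$. We do not obtain arbitrarily small $\lambda$. In particular, for the groups in Theorem \ref{t:mao} and $d=2$, that theorem is stronger.
\end{remark}

The proof starts from a system of triangles in a lattice, where the eigenvalue $1/2$ is unavoidable, and removes this eigenvalue by relations that hold in $G$ but not over $\R$. Section \ref{s:tri} sets up the language, and Section \ref{s:rel} shows that relations of bounded length suffice. In Section \ref{s:weil} we construct a lattice system whose size is polynomial in its rank. The relations are supplied in Section \ref{s:cyc} for cyclic groups and in Section \ref{s:exp} for groups of small exponent. Section \ref{s:high} passes to dimension $d$ and completes the proof of Theorem \ref{t:main}. Two open problems are stated in Section \ref{s:con}.

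\section{Triangle Systems and their Eigenvalues}\label{s:tri}

A \emph{triangle system} is a finite set $\Omega$ with an involution $y\mapsto-y$, together with a random triple $(y_1,y_2,y_3)\in\Omega^3$. We require that the law $\mu$ of the triple be invariant under permutations and under simultaneous negation, and that the law $\nu$ of $y_1$ have full support. The \emph{link operator} is the self-adjoint Markov operator $L$ on the real space $L^2(\nu)$ given by
\[
\langle Lf,g\rangle=\E\, f(y_1)g(-y_2).
\]
Let
\[
\|f\|_\mu^2=\int f(y_1)^2\,d\mu,\qquad
Q_\mu(f)=\int\big(f(y_1)^2-2f(y_1)f(-y_2)\big)\,d\mu .
\]
Thus $Q_\mu(f)=\langle(1-2L)f,f\rangle$. We use the same two integrals for measures $\mu$ that are not normalized. Even functions are orthogonal to odd functions with respect to both forms. Writing $f_i=f(y_i)$, the symmetry of $\mu$ gives
\begin{align}
3Q_\mu(f)&=\int(f_1+f_2+f_3)^2\,d\mu &&\text{for odd } f,\label{e:odd}\\
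3Q_\mu(f)&=\int\big((f_1-f_3)^2+f_2^2-2f_2(f_1+f_3)\big)\,d\mu &&\text{for even } f.\label{e:even}
\end{align}
Both integrands are invariant under permuting and negating the triple.

A \emph{realization} of $\Omega$ in $G$ is a map $\phi:\Omega\to G$ such that $\phi(-y)=-\phi(y)$, the image of $\phi$ generates $G$, and $\phi(y_1)+\phi(y_2)+\phi(y_3)=0$ almost surely.

\begin{definition}
An \emph{$\epsilon$-system in $G$} is a triangle system on a symmetric set $S\subset G$, for which the inclusion is a realization and $L\le\frac12-\epsilon$ on $1^\perp$. Its \emph{size} is $|S|$. We allow $0\in S$.
\end{definition}

By the min-max principle, the spectral condition holds if and only if $Q_\mu(f)\ge2\epsilon\|f\|_\mu^2$ on some subspace of codimension at most one.

\begin{remark}\label{r:barrier}
If $0\notin S$, then $L$ is the random walk operator of a vertex link in the Cayley complex with triangles $\{x,x+y_1,x-y_2\}$. By \eqref{e:odd}, a nonzero odd function whose sum on every triple vanishes is an eigenfunction with eigenvalue $1/2$. A lift of the system to $\Z$ is such a function.
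\end{remark}

We shall need one elementary example. Let $\Lambda\ge3$ be an integer, and let $B_1,B_2,B_3$ be independent binomial variables with parameters $(\Lambda^2,\frac12)$. The \emph{binomial system} is the set $[-\Lambda^2,\Lambda^2]\cap\Z$ with the triple $(B_1-B_2,\,B_2-B_3,\,B_3-B_1)$.

\begin{claim}\label{c:bin}
In the binomial system the function $b\mapsto b$ has eigenvalue $1/2$ and norm at most $\Lambda$. All other nontrivial eigenvalues lie in $[0,\frac14]$. Moreover $\nu(b)\ge c/\Lambda$ for $|b|\le3\Lambda$, where $c>0$ is absolute.
\end{claim}

\begin{proof}
Each of $2y_1$ and $-2y_2$ is a sum of $2\Lambda^2$ independent signs, and the two sums share $\Lambda^2$ of them. A function of such a sum is a combination of the elementary symmetric polynomials in the signs. The $j$-th of these is an eigenfunction with eigenvalue $\binom{\Lambda^2}{j}/\binom{2\Lambda^2}{j}\le2^{-j}$. The variance of $y_1$ is $\Lambda^2/2$, and the last assertion follows from Stirling's formula.
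\end{proof}

\section{Adding Short Relations}\label{s:rel}

Let $\phi$ be a realization of $\Omega$ in $G$ and let $K$ be a positive integer. A \emph{$K$-relation} is a random tuple $\by=(y_1,\dots,y_\ell)\in\Omega^\ell$, with $2\le\ell\le K$, such that the law of each $y_i$ is at most $K\nu$ and $\sum_i\phi(y_i)=0$ almost surely. The \emph{defect} of a function $f$ on $\by$ is
\[
\|f\|_{\by}=\Big(\E\big(\textstyle\sum_i f(y_i)\big)^2\Big)^{1/2}.
\]
Note that $\|f\|_\by\le K^{3/2}\|f\|$.

\begin{proposition}\label{p:rel}
Let $\cL$ be an $L$-invariant space of odd functions on $\Omega$ such that $L\le\frac25$ on $(\R1\oplus\cL)^\perp$. Suppose that a family of at most $K$ different $K$-relations satisfies
\begin{equation}\label{e:detect}
\|f\|\le K\max_\by\|f\|_\by\qquad\text{for all } f\in\cL .
\end{equation}
Then $G$ has an $\epsilon$-system of size at most $K|\Omega|^K$, where $\epsilon>0$ depends only on $K$.
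\end{proposition}

\begin{proof}
Implied constants depend only on $K$. Let $\mu_0$ be the image under $\phi$ of the law of the triple of $\Omega$. For a relation $\by$ put $z_j=\sum_{i\le j}\phi(y_i)$, so that $z_\ell=0$. Let $\mu_1$ be the sum, over all the relations and all $2\le j\le\ell$, of the law of
\[
(z_{j-1},\ \phi(y_j),\ -z_j),
\]
averaged over permutations and negation. We take $\mu=\mu_0+\delta\mu_1$ for a small $\delta=\delta(K)\in(0,1]$. Every element that occurs in $\mu$ is a sum of between $1$ and $K$ elements of $\phi(\Omega)$, which gives the size bound.

For $g:G\to\R$ let $f=g\circ\phi$. It suffices to prove $\|g\|_\mu^2=O(Q_\mu(g))$ on the hyperplane $\E_\nu f=0$. We may treat the odd and even parts of $g$ separately.

\emph{Even $g$.} Here $f\perp\R1\oplus\cL$, so $Q_{\mu_0}(g)\ge\frac15\|f\|^2$. Let
\[
B=\sum_{\by}\sum_{j\ge2}\E\big(g(z_j)-g(z_{j-1})\big)^2 .
\]
As $g(z_1)=f(y_1)$, we have $\E g(z_j)^2=O(\|f\|^2+B)$ for every $j$, and hence $\|g\|_\mu^2=O(\|f\|^2+B)$. By \eqref{e:even} and the Cauchy--Schwarz inequality,
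\[
3Q_{\mu_1}(g)\ge B-O\big(\|f\|(\|f\|+\sqrt B)\big)\ge\tfrac12B-O(\|f\|^2).
\]
For a sufficiently small $\delta$, which we now fix, it follows that $Q_\mu(g)\ge\frac1{10}\|f\|^2+\frac\delta6B$. This settles the even case.

\emph{Odd $g$.} Write $f=f'+f''$ with $f'\in\cL$ and $f''\perp\cL$. By \eqref{e:odd} the operator $1-2L$ is nonnegative on odd functions. Since $\cL$ is invariant, $Q_{\mu_0}(g)\ge\frac15\|f''\|^2$. Put $\eta_j=g(z_{j-1})+f(y_j)-g(z_j)$. Then
\begin{equation}\label{e:tele}
\sum_\by\sum_{j\ge2}\E\,\eta_j^2=3Q_{\mu_1}(g),\qquad
g(z_j)=\sum_{i=1}^jf(y_i)-\sum_{i=2}^j\eta_i .
\end{equation}
Taking $j=\ell$ and using $g(0)=0$, we obtain $\|f\|_\by^2=O(Q_{\mu_1}(g))$. By \eqref{e:detect},
\[
\|f'\|\le K\max_\by\|f\|_\by+K^{5/2}\|f''\| .
\]
Therefore $\|f\|^2=O(Q_{\mu_0}(g)+Q_{\mu_1}(g))$. By \eqref{e:tele} the same bound holds for each $\E g(z_j)^2$, and thus for $\|g\|_\mu^2$. Finally $Q_{\mu_0}(g)+Q_{\mu_1}(g)\le\delta^{-1}Q_\mu(g)$.
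\end{proof}

\section{An Expanding Orbit in the Weil Representation}\label{s:weil}

Let $\omega=e^{2\pi i/3}$ and $k=16$. For an odd integer $m=2h+1\ge3$ let
\[
R=\F_3[t]/(t^m-1),\qquad V=R^{2k}.
\]
We regard elements of $R$ as polynomials of degree at most $2h$, and write $\tau(a)$ for the coefficient of $t^{2h}$ in $a$. The pairing $\langle x,\xi\rangle=\tau(\sum_ix_i\xi_i)$ on $V$ is nondegenerate. The \emph{Heisenberg group} $\cH$ is generated by the operators
\[
\pi(a,\xi)\psi(x)=\omega^{\langle x,\xi\rangle}\psi(x+a),\qquad a,\xi\in V,
\]
on $\C^V$. It acts irreducibly, and $\cH/\langle\omega\rangle=V\oplus V$. For $B\in GL_{2k}(R)$ let $U_B\psi(x)=\psi(Bx)$. Let $EL_{2k}(R)$ be the group generated by the elementary matrices.

\begin{proposition}\label{p:weil}
There are a finite group $\Gamma$ of unitary operators on $\C^V$, a $\Gamma$-orbit $O\subset\Z[\omega]^V\setminus\{0\}$, and an exchangeable random triple $(\psi_1,\psi_2,\psi_3)\in O^3$ with $\Gamma$-invariant law, such that:
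\begin{enumerate}
\item[(i)] $\Gamma$ contains $\cH$ and all $U_B$ with $B\in EL_{2k}(R)$.
\item[(ii)] Both $|O|$ and the Euclidean length of the vectors of $O$ are $2^{O(m)}$.
\item[(iii)] $\psi_1+\psi_2+\psi_3=0$.
\item[(iv)] Give $O$ the uniform measure, define $A$ on $L^2(O)$ by $\langle Af,g\rangle=\E f(\psi_1)g(\psi_2)$, and let
\[
\cW=\{f:\ f(\psi)+f(\omega\psi)+f(\omega^2\psi)=0\text{ for all }\psi\in O\}.
\]
Then $\cW$ is $A$-invariant, $-\frac12\le A\le\frac25$ on $1^\perp$, and $A\ge-\frac13$ on $\cW^\perp$.
\end{enumerate}
\end{proposition}

The orbit is that of a theta vector in Weil's representation \cite{Weil}. As in \cite{EJ,KO}, the group is generated by three small subgroups defined over a polynomial ring. The spectral estimate is the angle argument of Dymara and Januszkiewicz \cite{DJ}, which is a version of Garland's method.

Let $R_j\subset R$ consist of the polynomials of degree at most $j$, and put
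\[
\psi_0=|V|\cdot1_{R_h^{2k}}.
\]
The Fourier transform $\widehat\psi_0(\xi)=\sum_x\psi_0(x)\omega^{-\langle x,\xi\rangle}$ is supported on the annihilator of $R_h^{2k}$, which is $R_{h-1}^{2k}$.

For $p\in\F_3[x_1,\dots,x_{2k}]$ of degree at most two, let $p^*(x_0,x)=x_0^2\,p(x/x_0)$, and let $D_p$ be multiplication by $\omega^{\tau(p^*(t^h,x))}$. In particular $D_1=\omega$. If $x\in R_h^{2k}$ and $\bar x\in\F_3^{2k}$ is its vector of $t^h$-coefficients, then
\begin{equation}\label{e:top}
\tau(p^*(t^h,x))=p(\bar x).
\end{equation}
For a quadratic form $p$ over $\F_3$, let $D'_p$ multiply the Fourier transform by $\omega^{\tau(t\,p(\xi))}$. This operator fixes $\psi_0$, since $t\,p(\xi)$ has degree at most $2h-1$ for $\xi\in R_{h-1}^{2k}$. Both $p\mapsto D_p$ and $p\mapsto D'_p$ are homomorphisms, and for $B\in GL_{2k}(\F_3)$
\begin{equation}\label{e:conj}
U_BD_pU_B^{-1}=D_{p\circ B},\qquad U_BD'_pU_B^{-1}=D'_{p\circ B^{-T}} .
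\end{equation}
Let $\Gamma$ be generated by the subgroups
\begin{align*}
\Gamma_1&=\Big\{U_B:\ B=\begin{pmatrix}I&J\\0&I\end{pmatrix},\ J\in M_k(\F_3)\Big\},\\
\Gamma_2&=\{D'_p:\ p\text{ depends only on the last }k\text{ variables}\},\\
\Gamma_3&=\{D_p:\ p\text{ depends only on the first }k\text{ variables}\},
\end{align*}
and let $O=\Gamma\psi_0$. The groups $\Gamma_1$ and $\Gamma_2$ fix $\psi_0$. The groups $\Gamma_2$ and $\Gamma_3$ commute, as they act on different variables. Let $N_2$ be the group of all the $D'_p$, and $N_3$ the group of all the $D_p$.

\begin{claim}\label{c:char}
Let $j\in\{2,3\}$. A nontrivial character of $N_j$ is trivial on $\gamma\Gamma_j\gamma^{-1}$ for at most a $1/400$ fraction of $\gamma\in\Gamma_1$. In particular these conjugates generate $N_j$, so that $N_j\subset\Gamma$.
\end{claim}

\begin{proof}
Let $j=3$ and write the character as $D_p\mapsto\omega^{\chi(p)}$. Split $x=(x',x'')$ into halves. Squares of affine functions span the polynomials of degree at most two, so
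\[
q(c,u,v)=\chi\big((c+u\cdot x'+v\cdot x'')^2\big)
\]
is a nonzero quadratic form. By \eqref{e:conj}, triviality on the conjugate given by $J$ implies $q(c,u,J^Tu)=0$ for all $c$ and $u$.

A nonzero polynomial of degree at most two over $\F_3$ vanishes on at most two thirds of the points. Choose $c_0,v_0$ with $q(c_0,\cdot,v_0)\not\equiv0$. At least $3^{k-1}$ vectors $u$ satisfy $q(c_0,u,v_0)\ne0$, and among them are linearly independent $u_1,\dots,u_{k-1}$. The vectors $J^Tu_i$ are independent and uniform, and $q(c_0,u_i,\cdot)\not\equiv0$. The fraction is therefore at most $(2/3)^{15}<1/400$. For $j=2$ use $q(c,u,v)=\chi((u\cdot\xi''+v\cdot\xi')^2)$ and $-J$ in place of $J^T$.
\end{proof}

\begin{claim}\label{c:group}
The group $\Gamma$ is finite, $O\subset\Z[\omega]^V$, and (i) and (ii) hold.
\end{claim}

\begin{proof}
Let $\Gamma'$ be generated by $\Gamma$, $\cH$ and the $U_B$ with $B$ elementary. It normalizes $\cH$, and conjugation gives an $R$-linear action $\theta$ on $V\oplus V$. Explicitly, if the quadratic part of $p$ is $x^TSx$ with $S$ symmetric, then
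\[
\theta(D_p)=\begin{pmatrix}I&0\\S&I\end{pmatrix},\qquad
\theta(D'_p)=\begin{pmatrix}I&-tS\\0&I\end{pmatrix},\qquad
\theta(U_B)=\begin{pmatrix}B^{-1}&0\\0&B^T\end{pmatrix}.
\]
An element of $\ker\theta$ induces an inner automorphism of $\cH$. By Schur's lemma it is an element of $\cH$ times a scalar $c$. Now $\Gamma'$ is generated by matrices of order three over $\mathbb Q(\omega)$. Hence $c\in\mathbb Q(\omega)$, and taking determinants gives $c^{3|V|}=1$. As $|V|$ is a power of $3$, we get $c\in\langle\omega\rangle$. Thus $\ker\theta=\cH$ and $|\Gamma'|\le3|V|^2|R|^{16k^2}=2^{O(m)}$.

We next show that $\Gamma=\Gamma'$. Let $E_{ij}$ denote the matrix units. For distinct $i,j,l$ let $P=t(E_{ij}+E_{ji})$ and $S=E_{jl}+E_{lj}$. Since $PSP=SPS=0$,
\[
\left[\begin{pmatrix}I&P\\0&I\end{pmatrix},\begin{pmatrix}I&0\\S&I\end{pmatrix}\right]
=\begin{pmatrix}I+tE_{il}&0\\0&I-tE_{li}\end{pmatrix}.
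\]
By Claim \ref{c:char} this matrix lies in $\theta(\Gamma)$. The matrices $I+tE_{il}$ generate $EL_{2k}(R)$, because $[I+aE_{ij},I+bE_{jl}]=I+abE_{il}$ and $t^m=1$. Hence $\theta(\Gamma)=\theta(\Gamma')$.

The group $\Gamma\cap\cH$ contains $\omega$ and $D_{x_1}=\pi(0,t^he_1)$, and its image in $V\oplus V$ is a $\theta(\Gamma)$-invariant subgroup. Applying elementary matrices shows that this image contains $0\oplus V$. Applying $\theta(D'_p)$ with $S=I$ then shows that it contains $V\oplus0$. So $\cH\subset\Gamma$ and $\Gamma=\Gamma'$.

Finally, the $\pi(a,\xi)$ form an orthogonal basis of the operators on $\C^V$. For $\gamma\in\Gamma$ this gives
\[
|V|\,\gamma=\sum_{a,\xi}\operatorname{tr}\big(\gamma\,\pi(a,\xi)^{-1}\big)\,\pi(a,\xi).
\]
The traces are algebraic integers of $\mathbb Q(\omega)$, as $\Gamma$ is finite. Hence $\gamma\psi_0\in\Z[\omega]^V$. Also $\|\psi_0\|\le|V|^{3/2}$.
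\end{proof}

\begin{claim}\label{c:angle}
Consider a finite dimensional unitary representation of $\Gamma$ without nonzero invariant vectors, and let $\Pi_i$ be the projection onto the $\Gamma_i$-invariant vectors. If $v$ is fixed by $\Gamma_1$ and $\Gamma_2$, then $\|\Pi_3v\|^2\le\frac1{10}\|v\|^2$.
\end{claim}

\begin{proof}
Put $P_i=1-\Pi_i$ and let $j\in\{2,3\}$. The space of $N_j$-invariant vectors is preserved by $\Gamma_1$, and on it $P_1+P_j=P_1$. On its orthogonal complement, decomposing into characters of $N_j$ and applying Claim \ref{c:char} gives
\[
\|\Pi_j\Pi_1\|^2=\big\|\Pi_1\big(\E_{\gamma\in\Gamma_1}\gamma\Pi_j\gamma^{-1}\big)\Pi_1\big\|\le\tfrac1{400}.
\]
There $\|\Pi_1+\Pi_j\|\le1+\|\Pi_j\Pi_1\|\le\frac{21}{20}$. So all nonzero eigenvalues of $P_1+P_j$ are at least $\frac{19}{20}$. The same holds for $P_2+P_3$, since $P_2$ and $P_3$ commute. For $\Delta=P_1+P_2+P_3$ we obtain
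\[
\Delta^2=\sum_{i<j}(P_i+P_j)^2-\Delta\ge\tfrac{19}{10}\Delta-\Delta=\tfrac9{10}\Delta .
\]
As $\ker\Delta=0$, it follows that $\Delta\ge\frac9{10}$. Now use $\langle\Delta v,v\rangle=\|v\|^2-\|\Pi_3v\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:weil}]
It remains to define the triple and to verify (iii) and (iv). Let $\ell$ be a uniform affine function over $\F_3$ of the first $k$ variables. Let $p=\pm(1+\ell^2)$ with a uniform sign, and $g=D_p\in\Gamma_3$. For an independent uniform $\gamma\in\Gamma$ put
\[
(\psi_1,\psi_2,\psi_3)=(\gamma\psi_0,\ \gamma g\psi_0,\ \gamma g^2\psi_0).
\]
This triple is exchangeable, because $g^3=1$ and $g^{-1}$ has the same law as $g$. The polynomial $p$ has no zeros over $\F_3$, so \eqref{e:top} gives $(1+g+g^2)\psi_0=0$. This is (iii).

Lift $f\in L^2(O)$ to the vector $v(\gamma)=f(\gamma\psi_0)$ of the right regular representation. Then $v$ is fixed by $\Gamma_1$ and $\Gamma_2$, and $\langle Af,f\rangle=\langle(\E g)v,v\rangle$. On the eigenspace of a character $D_p\mapsto\omega^{\chi(p)}$ of $\Gamma_3$, the operator $\E g$ is the scalar
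\[
\alpha_\chi=\operatorname{Re}\big(\omega^{\chi(1)}\,\E_\ell\,\omega^{q(\ell)}\big),\qquad q(\ell)=\chi(\ell^2).
\]
If $\chi\ne0$ then $q\neq0$. If $q$ has rank at least two, the Gauss sum has modulus at most $\frac13$. If $q$ has rank one, write $q=c\beta^2$ with $c=\pm1$ and $\beta$ linear. Then $\E\,\omega^{q}=ci/\sqrt3$ and $\chi(1)=q(1)\in\{0,c\}$. Thus $\alpha_\chi=0$ if $\chi(1)=0$, and $\alpha_\chi=-\frac12$ otherwise.

It follows that $A\ge-\frac12$. For $f\perp1$, Claim \ref{c:angle} gives
\[
\langle Af,f\rangle\le\tfrac13\|v\|^2+\tfrac23\|\Pi_3v\|^2\le\tfrac25\|f\|^2 .
\]
The space $\cW^\perp$ consists of the functions invariant under $D_1=\omega$. It is preserved by $A$, and only characters with $\chi(1)=0$ occur in it. Hence $A\ge-\frac13$ there.
\end{proof}

\section{Cyclic Groups}\label{s:cyc}

We now establish the two-dimensional core of Theorem \ref{t:cyclic}.

\begin{proposition}\label{p:cyc}
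There is an absolute $\epsilon>0$ such that for every $n\ge3$, the group $\Z/n$ has an $\epsilon$-system of size $(\log n)^{O(1)}$.
\end{proposition}

Let $m\ge3$ be the least odd integer with $2^{m-1}\ge\log n$, and take $V,\Gamma,O$ from Proposition \ref{p:weil}. The idea is to write the digits of a multiple of $n$ along a long path in $V$. The path is traced by boundedly many elements of $\Gamma$, so that a single short relation checks all its steps.

\paragraph{A long path.}
For $x\in V$ let $a(x)$ and $c(x)$ be the constant coefficients of $x_1$ and $x_3$. We view $x_1$ as a circular tape, $a$ as the scanned symbol and $c$ as a carry. A \emph{step} changes $(a,c)$ according to
\[
(0,0)\to(0,0),\quad(1,0)\to(1,0),\quad(0,1)\to(1,0),\quad(1,1)\to(0,1),\quad(2,0)\to(2,1),
\]
and then applies $\diag(t^{-1},t,1,\dots,1)$. This matrix lies in $EL_{2k}(R)$ by Whitehead's lemma. For other values of $(a,c)$ no step is defined.

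Start from the state $x^0=(2t^{m-1},0,1,0,\dots,0)$. The tape holds a binary counter with $m-1$ digits, followed by the marker $2$. Every $m$ steps increase the counter by one, until it overflows and the process stops with $(a,c)=(2,1)$. This gives states $x^0,\dots,x^N$, where $N=m2^{m-1}-1$. They are distinct, since the process is deterministic and stops. Only $x^N$ has $(a,c)=(2,1)$.

Let $P_{a,c}$ be multiplication by the indicator of $\{x:a(x)=a,\ c(x)=c\}$. Then $9P_{a,c}$ is a sum of nine elements of $\cH$. For each of the five pairs above, the step agrees on this set with an affine bijection of $V$, and composition with that bijection is an element $\gamma_{a,c}\in\Gamma$. Define
\[
u_1=54-\sum_{(a,c)}9P_{a,c}\,\gamma_{a,c},\qquad u_2=9P_{2,1},
\]
where the sum is over the five pairs. We regard $u_1$ and $u_2$ as formal signed sums of $99$ and $9$ elements of $\Gamma$.

\paragraph{The realization.}
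Put $w_N=80|V|$. Since $6^{N+1}\ge n$, there are digits $T_0,\dots,T_N\in\{0,\dots,5\}$ with $\sum_iT_i6^i\equiv6^{N+1}w_N\pmod n$. Define $w_{i-1}=6w_i-T_i$ for $i=N,\dots,0$. Then $w_{-1}\equiv0\pmod n$. For $\psi\in\Z[\omega]^V$ consider the integers
\[
r_i(\psi)=\psi(x^i)+\overline{\psi(x^i)},\qquad W(\psi)=\sum_{i=0}^Nw_ir_i(\psi),
\]
\[
\beta_1(\psi)=9\sum_{i=0}^NT_ir_i(\psi),\qquad \beta_2(\psi)=9w_Nr_N(\psi).
\]
We have $(u_1\psi)(x^i)=54\psi(x^i)-9\psi(x^{i+1})$ for $i<N$, and $(u_1\psi)(x^N)=54\psi(x^N)$. Therefore
\begin{equation}\label{e:cong}
W(u_1\psi)\equiv\beta_1(\psi)\pmod n,\qquad W(u_2\psi)=\beta_2(\psi).
\end{equation}

Let $\rho$ be the norm of $r_N$ in $L^2(O)$. As $O$ is invariant under translations and under $\omega$, we have $\rho^2=2\|\psi_0\|^2/|V|\ge1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:b1}
|\beta_1(\psi)|\le90\sqrt{|V|}\,\|\psi_0\|\le72|V|\rho\qquad(\psi\in O).
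\end{equation}

\begin{claim}\label{c:flat}
The set $O'=\{\psi\in O:|r_N(\psi)|\le5\rho\}$ has measure at least $\frac{24}{25}$, and $\|1_{O'}r_N\|\ge\rho/5$.
\end{claim}

\begin{proof}
The first assertion is Chebyshev's inequality. Let $f=|r_N|$. Three reals with sum zero satisfy $\sum_{i<j}|a_ia_j|\ge|\sum_{i<j}a_ia_j|=\frac12\sum a_i^2$. By Proposition \ref{p:weil}(iii) and (iv),
\[
\tfrac12\rho^2\le\langle Af,f\rangle\le(\E f)^2+\tfrac25\big(\rho^2-(\E f)^2\big).
\]
So $\E f\ge\rho/\sqrt6>2\rho/5$. The complement of $O'$ contributes at most $\rho/5$ to $\E f$. Hence $\|1_{O'}f\|\ge\E1_{O'}f\ge\rho/5$.
\end{proof}

Let $\Lambda=\lceil3600|V|\rho\rceil$. Then $|\beta_1|\le\Lambda$ on $O$ and $|\beta_2|\le\Lambda$ on $O'$. Define
\[
\Omega=\{\pm1\}\times O\times\big([-\Lambda^2,\Lambda^2]\cap\Z\big),\qquad -(\sg,\psi,b)=(-\sg,\psi,-b).
\]
Its triple is $(\sg,\psi_i,b_i)_{i=1}^3$, where $\sg$ is one uniform sign, $(\psi_i)$ comes from Proposition \ref{p:weil}, $(b_i)$ comes from the binomial system, and the three are independent. The map
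\[
\phi(\sg,\psi,b)=\sg\,W(\psi)+b\pmod n
\]
is a realization in $\Z/n$. Its image generates, since it contains two consecutive residues.

\begin{proof}[Proof of Proposition \ref{p:cyc}]
We have $|\Omega|=2^{O(m)}=(\log n)^{O(1)}$. It thus suffices to verify the hypotheses of Proposition \ref{p:rel} with an absolute $K$. Take
\[
\cL=\{F(\sg,\psi,b)=\sg f(\psi)+\alpha b:\ f\in L^2(O),\ \alpha\in\R\}.
\]
Let $L'$ be the link operator of the binomial system. Then $L$ acts as $A\otimes L'$ on the functions of $(\psi,b)$, and as $-A\otimes L'$ on $\sg$ times such functions. So $\cL$ is invariant. By Claim \ref{c:bin} and Proposition \ref{p:weil}(iv), the eigenvalues on $(\R1\oplus\cL)^\perp$ are at most $\frac25$ for functions of $\psi$ alone, and at most $\frac14$ in all other cases.

We define relations $\by_1$ and $\by_2$. For $j\in\{1,2\}$ write $u_j=\sum_{i=1}^\ell\sg_i\gamma_i$. Choose $\psi$ uniformly from $O$ if $j=1$, and from $O'$ if $j=2$. Choose independent uniform integers $a_1,\dots,a_\ell\in[-\Lambda,\Lambda]$ and put $a_{\ell+1}=a_1$. Let
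\[
y_i=(\sg_i,\gamma_i\psi,b_i),\qquad b_1=a_1-a_2-\beta_j(\psi),\qquad b_i=a_i-a_{i+1}\quad(i\ge2).
\]
By \eqref{e:cong}, $\sum_i\phi(y_i)=0$. Given $\psi$, each $b_i$ lies in $[-3\Lambda,3\Lambda]$ and takes any value with probability at most $1/\Lambda$. By Claims \ref{c:bin} and \ref{c:flat}, the law of $y_i$ is at most an absolute constant times $\nu$.

Let $F=\sg f+\alpha b\in\cL$ and $\delta_j=\|F\|_{\by_j}$. On $\by_j$ we have
\[
\sum_iF(y_i)=\sum_i\sg_if(\gamma_i\psi)-\alpha\beta_j(\psi).
\]
For $j=1$ the sum on the right is $54f$ minus $45$ translates of $f$, so its norm is at least $9\|f\|$. For $j=2$ its norm in $L^2(O)$ is at most $9\|f\|$. Using \eqref{e:b1} and Claim \ref{c:flat},
\[
\delta_1\ge9\|f\|-72|V|\rho|\alpha|,\qquad
\delta_2\ge144|V|\rho|\alpha|-9\|f\| .
\]
Hence $72|V|\rho|\alpha|\le\delta_1+\delta_2$ and $9\|f\|\le2\delta_1+\delta_2$. Thus $\|F\|\le\|f\|+\Lambda|\alpha|=O(\delta_1+\delta_2)$, which is \eqref{e:detect}.
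\end{proof}

\section{Groups of Small Exponent}\label{s:exp}

When the rank is large, the orbit $O$ is used to carry the generators of the group, and the exponent is encoded in a small matrix.

\begin{proposition}\label{p:exp}
There is an absolute $\epsilon>0$ such that every $G$ with $|G|\ge3$ and exponent $e$ has an $\epsilon$-system of size $(\log|G|)^{O(\log e)}$.
\end{proposition}

\begin{claim}\label{c:matrix}
For $e\ge2$ there are a set $I$ of size $O(\log e)$, a matrix $M\in\Z^{I\times I}$ and a vector $w\in\Z^I$ with the following properties. Some entry of $w$ is $1$, and $Mw\equiv0\pmod e$. Every row and column of $M$ has $\ell^1$-norm at most $8$. For all real $z$ we have $\|Mz\|\ge c\|z\|$, where $c>0$ is absolute.
\end{claim}

\begin{proof}
Let $b=\lceil\log e\rceil$ and choose $T_0,\dots,T_b\in\{0,1,2,3\}$ with $\sum T_i4^i\equiv2^{2b+3}\pmod e$. In the variables $z=(u_0,\dots,u_b,v_0,\dots,v_b)$, with the convention $v_{-1}=0$, the rows of $M$ are the $2b+2$ forms
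\[
2u_i-u_{i+1}\ \ (0\le i<b),\qquad 2v_i-v_{i-1}-T_iu_i\ \ (0\le i\le b),\qquad v_b-4u_b .
\]
For $w$ take $u_i=2^i$, $v_b=2^{b+2}$, and $v_{i-1}=2v_i-T_i2^i$ for $i\ge1$. All the forms vanish on $w$ except for $2v_0-T_0u_0=2^{2b+3}-\sum T_i4^i$, which is divisible by $e$.

Now let $z$ be real and $\delta=\|Mz\|$. Solving the first two recurrences gives
\[
u_i=2^{i-b}u_b+u_i',\qquad v_i=\sum_{j\le i}2^{j-i-1}T_ju_j+v'_i,\qquad \|u'\|,\|v'\|\le\delta .
\]
Hence $|v_b|\le\frac32\sum_{j\le b}4^{j-b}|u_b|+O(\delta)\le2|u_b|+O(\delta)$. As $|v_b-4u_b|\le\delta$, we get $u_b=O(\delta)$. The displayed formulas then give $\|z\|=O(\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exp}]
Apply Proposition \ref{p:weil} with the least odd $m\ge3$ for which $|V|>\log|G|$. The orbit $O$ spans $\C^V$, so the lattice $\Z O$ has rank at least $|V|$. Its quotient by the sublattice $D$ generated by $O-O$ is cyclic. Hence $D$ contains all but at most one vector of some basis of $\Z O$. Since $G$ is generated by at most $\log|G|$ elements, there is a homomorphism $\chi:\Z O\to G$ with $\chi(D)=G$.

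Take $I,M,w$ from Claim \ref{c:matrix}. Let $\Omega=\{\pm1\}\times O^I$, where negation changes the sign. The triple of $\Omega$ consists of one common uniform sign and independent copies of $(\psi_1,\psi_2,\psi_3)$ in the coordinates. Then $|\Omega|=(\log|G|)^{O(\log e)}$, and
\[
\phi\big(\sg,(\psi_i)_{i\in I}\big)=\sg\sum_iw_i\chi(\psi_i)
\]
is a realization. Indeed, varying a coordinate with $w_i=1$ shows that the image generates $\chi(D)=G$.

Let $\cL$ consist of the functions $F=\sg\sum_if_i(\psi_i)$ with all $f_i\in\cW$. The link operator is $A^{\otimes I}$ on even functions and $-A^{\otimes I}$ on odd ones. A product of eigenfunctions with at least two nonconstant factors has eigenvalue at most $\frac14$. With exactly one nonconstant factor, the eigenvalue is at most $\frac25$ in the even case, and at most $\frac13$ in the odd case if that factor lies in $\cW^\perp$. The function $\sg$ has eigenvalue $-1$. So $\cL$ is invariant and $L\le\frac25$ on $(\R1\oplus\cL)^\perp$.

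By K\H{o}nig's edge colouring theorem, $M=\sum_s\sg_sM_s$ is a signed sum of at most $16$ partial permutation matrices. Choose a permutation $\pi_s$ of $I$ and a set $I_s\subset I$ such that the ones of $M_s$ are at the positions $(\pi_s(i),i)$, $i\in I_s$. Let $(\psi_j)_{j\in I}$ be uniform in $O^I$. For $a\in\{0,1,2\}$, let $y_{s,a}\in\Omega$ have sign $\sg_s$, and let its $i$-th coordinate be $\psi_{\pi_s(i)}$ for $i\in I_s$ and $\omega^a\psi_{\pi_s(i)}$ otherwise. Its law is at most $2\nu$. For $F\in\cL$,
\[
\sum_{s,a}F(y_{s,a})=3\sum_j\sum_iM_{ji}f_i(\psi_j).
\]
The same identity with $w_i\chi$ in place of $f_i$ gives $\sum\phi(y_{s,a})=3\sum_j(Mw)_j\chi(\psi_j)=0$. So $\by=(y_{s,a})$ is a $48$-relation. The terms with different $j$ are independent and have mean zero. Therefore
\[
\|F\|_\by^2=9\sum_j\Big\|\sum_iM_{ji}f_i\Big\|^2\ge9c^2\sum_i\|f_i\|^2=9c^2\|F\|^2,
\]
and Proposition \ref{p:rel} applies.
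\end{proof}

\section{From Triangles to Simplices}\label{s:high}

To reach dimension $d$ we sample $d+1$ points, with repetition, from a random triangle, and then separate the repeated points. Sampling in this way from the edges of a graph underlies the product constructions of \cite{LMY,Gol21}. Fix $\epsilon\in(0,\frac12]$ that is valid in Propositions \ref{p:cyc} and \ref{p:exp}, and put
\[
\lambda_1=\tfrac12-\tfrac\epsilon3,\qquad\lambda_0=\tfrac12-\tfrac\epsilon6 .
\]

A \emph{configuration} in $G$ is a random tuple $(Z_0,\dots,Z_d)\in G^{d+1}$ whose law is invariant under permutations and translations, and which has the following two properties.
\begin{enumerate}
\item[(a)] The support $S$ of $Z_1-Z_0$ contains $0$ and generates $G$.
\item[(b)] For $0\le j\le d-2$, conditionally on any value of $(Z_0,\dots,Z_j)$, every $f:G\to\R$ satisfies
\[
0\le\Cov\big(f(Z_{j+1}),f(Z_{j+2})\big)\le\lambda_1\Var f(Z_{j+1}).
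\]
\end{enumerate}
Its \emph{size} is $|S|$. It is \emph{$\eta$-diffuse} if $\Pr[Z_{j+1}=x\mid Z_0,\dots,Z_j]\le\eta$ for all $x$ and all $0\le j<d$.

\begin{claim}\label{c:sample}
If $|G|\ge3$ and $G$ has an $\epsilon$-system on $S$, then $G$ has a $\frac13$-diffuse configuration of size at most $|S|+1$.
\end{claim}

\begin{proof}
We first discard the triples that contain $0$. Let $\mu'$ be the restriction of $\mu$ to the remaining triples, and $S'$ the set of elements that occur in them. If $f(0)=0$, the permutations of $(s,-s,0)$ together contribute zero to $Q_\mu(f)$. Hence $Q_\mu=Q_{\mu'}$ on the functions supported on $S\setminus\{0\}$.

This space has dimension at least two, as $|G|\ge3$, and $Q_\mu$ cannot be nonpositive on a two-dimensional space. So $\mu'\ne0$. Moreover $S'=S\setminus\{0\}$, since for any missing $s$ the form would be nonpositive on the span of $1_{S'}$ and $1_{\{s\}}$. As $\|f\|_{\mu'}\le\|f\|_\mu$, the normalization of $\mu'$ is an $\epsilon$-system on $S'$.

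Let $(s_1,s_2,s_3)$ be its triple and let $x\in G$ be uniform. The three points $x,\,x+s_1,\,x-s_2$ are distinct and exchangeable. Let $\Delta$ be the set they form, and choose $Z_0,\dots,Z_d$ independently and uniformly from $\Delta$. Property (a), the size bound and diffuseness are clear.

Given $Z_0,\dots,Z_j$, the law of $\Delta$ is its original law conditioned on containing these points. The covariance in (b) equals $\Var\big(\frac13\sum_{z\in\Delta}f(z)\big)\ge0$. There are three cases.

If three distinct points are given, the covariance is zero. If two are given and $z$ is the third vertex, the covariance is $\frac19\Var f(z)$, while $\Var f(Z_{j+1})\ge\frac13\Var f(z)$. If only one point $x$ is given, put $g(s)=f(x+s)$. The covariance is then
\[
\tfrac19\Var\big(g(s_1)+g(-s_2)\big)\le\tfrac{3-2\epsilon}9\Var g(s_1),
\]
while $\Var f(Z_{j+1})\ge\frac23\Var g(s_1)$. In each case (b) holds.
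\end{proof}

\begin{claim}\label{c:ops}
Each of the following operations yields a configuration.
\begin{enumerate}
\item[(i)] Take the independent product of configurations in $G_1$ and $G_2$. Sizes multiply, and so do the diffuseness parameters.
\item[(ii)] Apply a surjective homomorphism that is injective on $S$. Size and diffuseness are unchanged.
\item[(iii)] Lift the points of a configuration in $G/H$ to $G$, independently and uniformly. The size is multiplied by $|H|$, and the diffuseness parameter is divided by $|H|$.
\end{enumerate}
\end{claim}

\begin{proof}
Property (b) says that the Markov operator of the conditional law of $(Z_{j+1},Z_{j+2})$ has its nontrivial spectrum in $[0,\lambda_1]$. This is preserved by tensor products, which gives (i). The differences $Z_i-Z_0\in S$ are independent of $Z_0$, and (b) and diffuseness depend only on their joint law. In (ii) these differences are merely relabelled. In (iii), replacing $f$ by its averages over the cosets of $H$ leaves the covariance unchanged and does not increase the variance. The remaining assertions are immediate.
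\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $\theta=\epsilon/10$, $\eta=\theta/d^2$ and $u=\lceil\log(1/\eta)\rceil=O(\log d)$. Assume that $|G|\ge1/\eta$.

\emph{Step 1: configurations in quotients.} Let $r$ attain the minimum in the definition of $\kappa(G)$. The invariant factors of a quotient of $G$ divide those of $G$. So every quotient is a direct sum of at most $r$ cyclic groups and a group of exponent dividing $n_{r+1}$. For summands of order at least three apply Propositions \ref{p:cyc} and \ref{p:exp} and Claim \ref{c:sample}. For summands of order two take independent uniform points. By Claim \ref{c:ops}(i), every nontrivial quotient of $G$ has a $\frac12$-diffuse configuration of size at most
\[
D=(\log|G|)^{O(\kappa(G))}.
\]

\emph{Step 2: an $\eta$-diffuse configuration in $G$.} Let $P=D^{2u}$, and let $G_0$ be the sum of the Sylow subgroups of $G$ for the primes up to $P$.

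Suppose that $|G_0|\ge1/\eta$. A composition series of $G_0$ then contains a subgroup $H$ with $1/\eta\le|H|\le P/\eta$. Lift the configuration of $G/H$, which is the constant one if $H=G$, by Claim \ref{c:ops}(iii).

Otherwise $G'=G/G_0$ is nontrivial, and its nonzero elements have order greater than $P$. Take the product of $u$ copies of its configuration. This product is $\eta$-diffuse, with difference set $S^u$. Let $a_1=1$, choose $a_2,\dots,a_u$ independently and uniformly modulo $|G'|$, and consider the surjection $(x_i)\mapsto\sum a_ix_i$ from $(G')^u$ onto $G'$. Two distinct elements of $S^u$ have the same image with probability less than $1/P$, and there are fewer than $P$ pairs. So some choice is injective on $S^u$. Apply Claim \ref{c:ops}(ii), and then (iii) with $H=G_0$.

In both cases we obtain an $\eta$-diffuse configuration $(Z_0,\dots,Z_d)$ in $G$ of size at most
\[
D^{2u+1}/\eta=(\log|G|)^{O(\kappa(G)\log d)}.
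\]

\emph{Step 3: the complex.} Give a set $\{x_0,\dots,x_d\}$ of $d+1$ distinct points the weight $\Pr[Z_i=x_i\text{ for all }i]$. Let $X$ be the Cayley complex generated by the sets of positive weight.

Let $\sigma=\{x_0,\dots,x_j\}$, where $0\le j\le d-2$, be a face of $X$ or a single point, and condition on $Z_i=x_i$ for $i\le j$. Let $p(a,b)$ be the probability that $(Z_{j+1},Z_{j+2})=(a,b)$. Let $p'(a,b)$ be the probability that, in addition, $Z_0,\dots,Z_d$ are distinct. Both are symmetric, and we denote their marginals by $p(a)$ and $p'(a)$. The edge weights of $X_\sigma$ are proportional to $p'$. By diffuseness and the union bound,
\begin{equation}\label{e:marg}
p'(a)\ge(1-d^2\eta)\,p(a)=(1-\theta)\,p(a)\qquad(a\notin\sigma).
\end{equation}
For $\sigma=\{0\}$ this shows that the neighbours of $0$ are exactly the nonzero elements in the support of $Z_1-Z_0$. So $X$ is connected and has the required degree.

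Let $f$ be a function on the vertices of $X_\sigma$, extended by zero. Since $p-p'$ is symmetric and nonnegative, \eqref{e:marg} gives
\[
\Big|\sum_{a,b}\big(p(a,b)-p'(a,b)\big)f(a)f(b)\Big|\le\theta\sum_ap(a)f(a)^2 .
\]
By (b) and \eqref{e:marg}, the Rayleigh quotient $\sum p'(a,b)f(a)f(b)\big/\sum p'(a)f(a)^2$ is therefore always at least $-\theta/(1-\theta)\ge-\lambda_0$. On the hyperplane $\sum p(a)f(a)=0$ it is at most $(\lambda_1+\theta)/(1-\theta)\le\lambda_0$. The min-max principle yields $\lambda(X_\sigma)\le\lambda_0$.
\end{proof}

\section{Concluding Remarks}\label{s:con}

Theorem \ref{t:main} gives polylogarithmic degree when the rank or the exponent of $G$ is bounded. Its bound is weakest for groups such as $(\Z/p)^r$ with $r$ close to $\log p$, where it is $\exp\big(O(\sqrt{\log|G|}\,\log\log|G|)\big)$ for fixed $d$. The loss arises because Section \ref{s:cyc} uses a separate system for each cyclic factor, while Section \ref{s:exp} uses separate copies of $O$ for each digit of the exponent. We expect that it can be avoided.

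\begin{conjecture}
There is a $\lambda<1/2$ such that for each fixed $d\ge2$, every sufficiently large abelian group $G$ carries a $d$-dimensional Cayley $\lambda$-local spectral expander of degree $(\log|G|)^{O(1)}$.
\end{conjecture}

Proposition \ref{p:rel} is perturbative, and it moves the second eigenvalue only slightly below $1/2$. We do not know whether Theorem \ref{t:mao} has a full analogue in groups of prime order.

\begin{question}
Is it true that for every fixed $\lambda>0$ and all large primes $p$, the group $\Z/p$ carries a $2$-dimensional Cayley $\lambda$-local spectral expander of degree $p^{o(1)}$?
\end{question}

\end{document}
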